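\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\sF}{\mathcal F}
\newcommand{\sI}{\mathcal I}
\newcommand{\sK}{\mathcal K}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sh}{\mathrm{sh}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}

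\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{setting}[subsection]{Setting}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\title[Algebraization and compactification]{Algebraization and the compactification problem\\ for formal schemes and rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an affine formal scheme of finite type over a complete discrete valuation ring can be compactified if and only if it is the completion of a scheme of finite type, in every characteristic and for arbitrary singularities. In particular, proper formal schemes and proper rigid spaces are locally algebraic, so that properness can replace smoothness in Elkik's algebraization theorem.
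\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $V$ be a complete discrete valuation ring with uniformizer $\pi$ and fraction field $K$. By Grothendieck's algebraization theorem \cite[5.4.5]{EGA}, a proper formal $V$-scheme with an ample line bundle is the completion of a projective scheme. Without the line bundle this fails already for formal K3 and abelian surfaces. Elkik \cite[Th\'eor\`eme~7]{Elk73} proved that a local statement survives under a smoothness hypothesis: a $V$-algebra $R$ topologically of finite type with smooth generic fiber is \emph{algebraizable}, that is, it is the $\pi$-adic completion of a $V$-algebra of finite type. This followed Artin's algebraization of isolated singularities \cite[Theorem~3.8]{Art69}. Some hypothesis is needed, because nonisolated singularities can have transcendental moduli, as Whitney \cite{Whi65} discovered.

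This leaves the problem of whether such singularities can occur on a proper space and, more generally, of which affine formal schemes and affinoids admit a compactification. We answer both questions:

\begin{bigthm}\label{thm main}
For a $V$-algebra $R$ topologically of finite type, the following are equivalent.
\begin{enumerate}
\item $R$ is algebraizable.
\item $\Spf R$ is an open subscheme of a proper $\pi$-adic formal $V$-scheme.
\item $\Sp R[1/\pi]$ is an admissible open subspace of a proper rigid $K$-space.
\end{enumerate}
\end{bigthm}

There is no assumption on the characteristic or the residue field, and $R$ may be nonreduced or have $\pi$-torsion. The content lies in the implication $(3)\Rightarrow(1)$. It says that every affine formal model of every affinoid in a proper rigid space is algebraizable, even if that space has no nonconstant meromorphic function. For example, if a proper scheme over the residue field has a flat formal lifting to $V$, then each of its affine open subschemes lifts to a flat affine $V$-scheme of finite type.

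In fact only the singular locus has to be proper, which gives a common generalization of Theorem~\ref{thm main} and of Elkik's theorem over $V$:

\begin{bigthm}\label{thm singular locus}
Let $X$ be a rigid $K$-space which is smooth outside a closed analytic subspace that is proper over $K$. If $R$ is topologically of finite type over $V$ and $\Sp R[1/\pi]$ is an admissible open subspace of $X$, then $R$ is algebraizable.
\end{bigthm}

Nagata's theorem \cite{Nag62} compactifies every separated variety, and the lack of an analog is a familiar obstacle in duality theory for formal schemes, cf.\ \cite{Nay05}. Combining Theorem~\ref{thm main} with Whitney's equation shows that the direct analog is false even for hypersurfaces.

\begin{bigcor}\label{cor nagata}
Let $\gamma=\sum_{i\geq0}\pi^{i^2}t^i$ and
\[
R=V\langle x,y,t\rangle/\big(xy(x-y)(x-ty)(x-\gamma y)\big).
\]
Then $\Spf R$ is not open in any proper $\pi$-adic formal $V$-scheme, and its generic fiber is not open in any proper rigid $K$-space.
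\end{bigcor}

We make no claim about nondiscrete valuations, about base rings of higher dimension, or about the compactification of nonaffine spaces.

The proof of Theorem~\ref{thm main} is by induction on the dimension. Popescu's theorem \cite{Pop86} places $R$ in a formal family with an algebraic member. If a large thickening of a nowhere dense subspace $Z$ is algebraizable, the family can be chosen to keep that thickening fixed. If moreover the family is trivial away from $Z$ in a suitable sense, it is trivial everywhere, and so $R$ is isomorphic to the algebraic member. This is a finite determinacy argument of the kind used in \cite{Tou68,Art69,Elk73}, where $Z$ is the singular locus. The induction forces us to allow generically nonreduced spaces, however, and these have nontrivial deformations at their generic points.

Properness is used to control those deformations. The local invariants of a coherent sheaf with tensors are meromorphic functions on a compactified frame bundle. By the rigid version of the Siegel--Thimm theorem, see Bosch \cite{Bos83}, the relations among these functions are algebraic, and so they can be imposed on the family. The use of meromorphic invariants to produce local symmetries appears in Dumitrescu's work on holomorphic geometric structures \cite{Dum01}.

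The nilpotent structure is turned into a sheaf with tensors in two different ways. In characteristic zero we use principal parts, and split off smooth factors as in the theory of isosingular loci \cite{Eph78,HM89}. In characteristic $p$ vector fields cannot be integrated and that argument breaks down. There we use Frobenius, and carry the tensors through the induction.

\subsection{Outline}
\begin{itemize}
\item Section~\ref{section determinacy}. We introduce tensor data and prove the finite determinacy statement.
\item Section~\ref{section meromorphic}. We compare algebraic and analytic differentials of meromorphic functions, in all characteristics.
\item Section~\ref{section versal}. A tensor datum on a geometrically reduced proper space becomes generically versal after adding finitely many tensors.
\item Section~\ref{section zero}. We describe the generic points of a nonreduced proper space in characteristic zero.
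\item Section~\ref{section proof}. We carry out the induction and deduce the three results above.
\end{itemize}

\subsection*{Notation and Conventions}
We write $P=V\langle z_1,\ldots,z_n\rangle$ and $\partial_k=\partial/\partial z_k$, and denote by $P^h$ the henselization of $V[z]$ along $(\pi)$. As $V[z]$ is excellent, $P^h\to P$ is a faithfully flat regular map of noetherian rings. By Popescu's theorem \cite{Pop86}, $P$ is therefore a filtered colimit of smooth $P^h$-algebras. In Sections~\ref{section determinacy}--\ref{section zero}, the letter $y$ stands for a finite set of formal variables. For a rigid space $X$, we denote by $\Omega_X$ the coherent sheaf of differentials and by $\Theta_X$ its dual. For irreducible components, normalization, and the generic smoothness of geometrically reduced rigid spaces we refer to \cite{Con99}.

\section{Tensor data and finite determinacy}\label{section determinacy}

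\subsection{Tensor data}
By a \emph{tensor construction} we mean a functor on modules of the form $T(E)=\bigoplus_iE^{\otimes a_i}$, for finitely many integers $a_i\geq0$.

\begin{definition}
A \emph{tensor datum} on a noetherian ring $R$ consists of a finite module $E$ and finitely many quotients $T_\lambda(E)\to M_\lambda$, where the $T_\lambda$ are tensor constructions. Tensor data on rigid spaces are defined likewise with coherent sheaves. If $R$ is topologically of finite type over $V$, a datum is \emph{algebraizable} if it is the base change of a datum on a $V$-algebra $B$ of finite type with $\widehat B\cong R$.
\end{definition}

The \emph{trivial datum} has $E=0$ and no quotients. It is algebraizable if and only if $R$ is.

\begin{setting}\label{setting presentation}
Let $(E,M_\lambda)$ be a tensor datum on $R=P/J$ and choose a surjection $P^d\to E$, with $d=0$ for the trivial datum. Set
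\[
F=P\oplus P^d\oplus\bigoplus_\lambda T_\lambda(P^d),\qquad M=R\oplus E\oplus\bigoplus_\lambda M_\lambda,\qquad N=\ker(F\to M),
\]
and fix generators $f=(f_1,\ldots,f_l)$ of $N$. Let $F^h\subset F$ be the set of vectors with coordinates in $P^h$.
\end{setting}

The group $G=\GL_d(P)\rtimes\Aut_V(P)$ acts semilinearly on $F$. For $g\in G$, the submodule $gN$ is the kernel attached to another presentation of the same datum.

\begin{lemma}\label{lemma presentation}
The datum is algebraizable if and only if $gN$ is generated by elements of $F^h$ for some $g\in G$.
\end{lemma}

\begin{proof}
If $gN$ is generated by $gN\cap F^h$, this intersection defines a datum on a quotient of $P^h$ whose completion is the given one. It descends to finite type, because $P^h$ is a filtered colimit of \'etale $V[z]$-algebras with completion $P$.

Conversely, let $(B,E_B,M_{\lambda,B})$ be an algebraization. Approximate modulo $\pi$ the images of the $z_k$ by elements of $B$, and those of the basis of $P^d$ by elements of $E_B$. This changes the presentation by an element of $G$, so we may assume that the images come from $B$ and $E_B$. As $V[z]\to B/\pi B$ is onto, generators $w_1,\ldots,w_s$ of $B$ satisfy polynomial equations $w_i=p_i(z)+\pi q_i(z,w)$. The algebra
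\[
P_1=V[z,w]/(w_i-p_i-\pi q_i)
\]
is \'etale over $V[z]$ along $\pi=0$ and equal to it modulo $\pi$, so its henselization is $P^h$. It surjects onto $B$. Base change to $P^h$ gives a map $F^h\to M^h$ inducing $F\to M$, and its kernel generates $N$ by flatness.
\end{proof}

\subsection{Deformations preserving algebraic relations}
The Lie algebra
\[
\fg=\bigoplus_kP\partial_k\oplus\gl_d(P)
\]
acts on $F$ and is normalized by $G$. Consider the $P$-linear map
\[
\theta:\fg\to M^l,\quad\xi\mapsto(\xi f_1,\ldots,\xi f_l),\qquad\text{and set}\quad Q=\coker\theta.
\]

Let $C\subset P$ be a finitely generated $V$-subalgebra containing the coordinates of the $f_i$. A \emph{$C$-deformation} of $f$ is a tuple
\[
f(y)=u\cdot\phi(f)\in F[[y]]^l,
\]
where $\phi:C\to P[[y]]$ is a $V$-algebra map reducing to the inclusion at $y=0$, and $u\in\GL_d(P[[y]])$ satisfies $u(0)=1$. Its \emph{initial form} is the lowest homogeneous part $\sum_{|\nu|=j}e_\nu y^\nu$ of its image in $M^l[[y]]$, if that image is nonzero. In that case $j\geq1$ and
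\begin{equation}\label{eq initial}
f(y)\equiv U(y)f+\sum_{|\nu|=j}\tilde e_\nu y^\nu\mod (y)^{j+1}
\end{equation}
for lifts $\tilde e_\nu\in F^l$ of the $e_\nu$ and an $l\times l$ matrix $U$ with $U(0)=1$.

\begin{definition}
We say that $f$ is \emph{determined} at a prime $\fp\subset P$ if there is a $C$ such that the coefficients of the initial form of every $C$-deformation vanish in $Q_\fp$.
\end{definition}

Any larger $C$ then has the same property. The notion is preserved when $f$ and $\fp$ are transformed by an element of $G$.

\begin{proposition}\label{prop determinacy}
In Setting~\ref{setting presentation}, let $I\supset J$ be an ideal of $P$. Assume that:
\begin{enumerate}
\item the induced datum on $R/I^mR$ is algebraizable for every $m$;
\item $f$ is determined at every associated prime of $Q$ which does not contain $I$.
\end{enumerate}
Then the datum on $R$ is algebraizable.
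\end{proposition}

\begin{proof}
Let $Q_0\subset Q$ be the submodule of elements killed by a power of $I$. By the Artin--Rees lemma there is a $c$ such that for all $m\geq c$
\begin{equation}\label{eq artin rees}
I^mQ\cap Q_0=0,\qquad I^mM^l\cap\theta(\fg)\subset\theta(I^{m-c}\fg).
\end{equation}
Fix $m=2c+1$ and set $N_m=N+I^mF$. Transforming the presentation by $G$ does not affect \eqref{eq artin rees}, so by (1) and Lemma~\ref{lemma presentation} we may assume that $N_m$ is generated by elements $h_s\in F^h$. Choose one $C$ which works for all the primes in (2). An element of $Q$ vanishing at these primes lies in $Q_0$. Hence the initial coefficients of any $C$-deformation map to $Q_0$.

\setcounter{step}{0}
\begin{step}
There are a $C$-deformation $f(y)\in N_m[[y]]^l$ and a tuple $\eta$ of elements of $\pi P$ such that $f(\eta)\in(F^h)^l$.
\end{step}

Write $f_i=\sum_s a_{is}h_s$, and let $C_1\subset P$ be the $P^h$-algebra generated by $C$ and the $a_{is}$. By Popescu's theorem, the inclusion factors as $C_1\to B\to P$ with $B$ smooth over $P^h$. The completion of $B\otimes_{P^h}P$ along the resulting section is the completed symmetric algebra of a finite projective $P$-module. Writing that module as a summand of a free module with basis $y$, we get a $P^h$-algebra map $\phi:B\to P[[y]]$. Every $P^h$-algebra map $B\to P$ which is congruent to the given one modulo $\pi$ extends to the completion, and so arises from $\phi$ by a substitution $y=\eta$ with entries in $\pi P$. As $B$ is smooth and $(P^h,\pi)$ is a henselian pair, one such map takes values in $P^h$. Now $f(y)=\phi(f)$ has the required properties, since $\phi(f_i)=\sum_s\phi(a_{is})h_s$.

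\begin{step}
There is a $\gamma\in\GL_d(P[[y]])\rtimes\Aut_{V[[y]]}(P[[y]])$, equal to the identity at $y=0$, such that $\gamma f(y)$ generates $N[[y]]$.
\end{step}

Let $\sum_{|\nu|=j}e_\nu y^\nu$ be the initial form of a $C$-deformation $f(y)\in N_m[[y]]^l$. Each $e_\nu$ lies in $I^mM^l$ and maps to $Q_0$. By \eqref{eq artin rees} we have $e_\nu=-\theta(\xi_\nu)$ for some $\xi_\nu=(v_\nu,A_\nu)\in I^{m-c}\fg$. Let $\gamma_j$ be the substitution $z\mapsto z+\sum v_\nu(z)y^\nu$ followed by the matrix $1+\sum A_\nu y^\nu$. Taylor expansion, with divided power derivatives, gives
\[
\gamma_jx\equiv x+\sum_\nu y^\nu\xi_\nu x\mod I^{2(m-c)}(y)^{2j}F[[y]]\qquad\text{for }x\in F.
\]
We have $\xi_\nu N\subset N_m$ by the choice of $\xi_\nu$, and $\xi_\nu(I^mF)\subset I^mF$ because $m-c\geq1$. Since $2(m-c)\geq m$, it follows that $\gamma_j$ maps $N_m[[y]]$ to itself. Thus $\gamma_jf(y)$ is again a $C$-deformation in $N_m[[y]]^l$, and its image in $M^l[[y]]$ has order greater than $j$. Iterating and passing to the $y$-adic limit, we obtain $\gamma$ with $\gamma f(y)\in N[[y]]^l$. This tuple generates $N[[y]]$ by Nakayama's lemma.

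\begin{step}
Specialization.
\end{step}

Write $\gamma^{-1}=u\circ\Phi$ with $u$ a matrix and $\Phi$ an automorphism of $P[[y]]$. Then $f(y)$ and $u\Phi(f)$ generate the same submodule. Substitute $y=\eta$. The composite of $\Phi|_P$ with this substitution is an endomorphism $\psi$ of $P$ congruent to the identity modulo $\pi$, hence an automorphism. So $f(\eta)$ generates $gN$ for $g=u(\eta)\circ\psi\in G$, and Lemma~\ref{lemma presentation} applies.
\end{proof}

\section{Reminder on meromorphic functions}\label{section meromorphic}

We use the following standard results. Proper morphisms of rigid spaces have coherent direct images and closed analytic images \cite{Kie67}. Coherent sheaves on a projective scheme over an affinoid algebra are equivalent to coherent sheaves on its analytification \cite{Kop74}. Coherent cohomology of a proper rigid space commutes with extension of the complete ground field \cite[Appendix~A]{Con06}.

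Let $Y$ be an irreducible reduced proper rigid space. A meromorphic function on $Y$ is a compatible family of elements of the total fraction rings of its affinoid opens, and these functions form a field $\sM(Y)$. We call the residue field $L$ at a minimal prime of an affinoid open a \emph{local function field} of $Y$. By irreducibility, a meromorphic function or differential form which vanishes over one local function field vanishes over all of them.

The finite generation statement below is due to Bosch \cite{Bos83}. We include a proof of the whole lemma, because we need the statement on differentials over imperfect fields.

\begin{lemma}\label{lemma thimm}
Assume that $Y$ is geometrically reduced. Then $\sM=\sM(Y)$ is a finitely generated separable extension of $K$, and for every local function field $L$ the map
\[
\Omega_{\sM/K}\otimes_\sM L\to\Omega_Y\otimes L
\]
is injective.
\end{lemma}

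\begin{proof}
Separability holds because $\sM\subset L$ and $L\otimes_KK'$ is reduced for all finite extensions $K'/K$.

Let $g_1,\ldots,g_t\in\sM$ be algebraically independent, let $\Gamma$ be the normalization of the closure of their graph in $Y\times\PP^t$, and let $h:\Gamma\to\PP^t$ be the projection. The image of $h$ is closed and algebraic and lies in no hypersurface, so $h$ is surjective. Let $\Gamma_1\subset\Gamma$ be a nowhere dense closed analytic subset. Choose $t$ hyperplanes over $K$ in succession, so that the preimage of each contains no irreducible component of the part of $\Gamma$, or of $\Gamma_1$, cut out by the earlier ones. We obtain a nonempty fiber of $h$ of pure dimension $\dim Y-t$ which is not contained in $\Gamma_1$. In particular $t\leq\dim Y$, and we may assume that the $g_i$ form a transcendence basis.

Any $g\in\sM$ satisfies an equation $\sum_{i\leq a}H_ig^i=0$, where the $H_i$ are forms of a common degree $e$ on $\PP^t$ and $H_a\neq0$. By normality $H_ag$ is a section of $h^*\sO(e)$. So $\sM$ embeds in the generic stalk of the algebraic coherent sheaf $h_*\sO_\Gamma$, and is finite over $K(g_1,\ldots,g_t)$.

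\smallskip\noindent\emph{Characteristic zero.} Let $s$ be the generic rank of $dh$, and choose $\Gamma_1$ so that on its complement $\Gamma$ is smooth and $dh$ has rank $s$. By the constant rank theorem in the completed local rings, the fibers of $h$ have dimension $\dim Y-s$ there. Comparing with the fiber found above gives $s=t$, as required.

\smallskip\noindent\emph{Characteristic $p$.} Let $Y'$ be the base change of $Y$ by the Frobenius of $K$. The relative Frobenius $Y\to Y'$ is finite, it makes $\sO_{Y'}$ a subsheaf of $\sO_Y$, and $\Omega_Y=\Omega_{Y/Y'}$. We first check that
\begin{equation}\label{eq frobenius functions}
\sM(Y')=K\sM^p.
\end{equation}
Let $\sI'$ be the ideal of denominators of $c\in\sM(Y')$, and set $\sI=\sI'\sO_Y$. The base change $\sI^{(p)}\subset\sO_{Y'}$ of $\sI$ is generated by $p$th powers of sections of $\sI'$. Hence
\[
c\in\Hom(\sI^{(p)},\sO_{Y'})=\Hom(\sI,\sO_Y)\otimes_{K,\mathrm{Frob}}K,
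\]
which proves \eqref{eq frobenius functions}.

Now let $b_1,\ldots,b_s\in\sM$ be a maximal family whose differentials are generically independent on $Y$, and let $g\in\sM$. For corresponding local function fields $L'\subset L$ of $Y'$ and $Y$ we have $L^p\subset L'$. Independence of differentials in $\Omega_{L/L'}$ is equivalent to $p$-independence over $L'$ \cite[Theorem~26.5]{Mat86}. So there is a unique expression
\[
g=\sum_{0\leq\alpha_i<p}c_\alpha b^\alpha,\qquad c_\alpha\in L'.
\]
By uniqueness the $c_\alpha$ glue to meromorphic functions on $Y'$. By \eqref{eq frobenius functions} the $db_i$ therefore span $\Omega_{\sM/K}$, and injectivity follows.
\end{proof}

\section{Versality of tensor data}\label{section versal}

Let $(E,M_\lambda)$ be a tensor datum on an affinoid algebra $A$, and let $\fp$ be a prime at which $E$ and the $M_\lambda$ are free. A basis $E_\fp\cong A_\fp^r$ determines a \emph{classifying point} $w\in\Gr(A_\fp)$, where $\Gr$ is a product of Grassmannians of quotients of the spaces $T_\lambda(K^r)$. A change of basis moves $w$ by the natural action of $\GL_r$.

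\begin{definition}
The datum is \emph{versal} at $\fp$ if, in addition, $\Sp A$ is smooth at $\fp$ and $w$ factors through a smooth $\GL_r$-stable locally closed $K$-subscheme $W\subset\Gr$ for which the map
\begin{equation}\label{eq versal}
\Theta_{\Sp A,\fp}\oplus\gl_r(A_\fp)\to w^*\Theta_W
\end{equation}
is surjective.
\end{definition}

\begin{proposition}\label{prop generic versality}
Let $\Sigma$ be a geometrically reduced proper rigid space with a tensor datum $(E,M_\lambda)$. After adding finitely many quotients to the datum, there is a nowhere dense closed analytic subset $Z\subset\Sigma$ such that on every affinoid open the datum is versal at all primes outside $Z$.
\end{proposition}

\begin{proof}
A quotient supported on one irreducible component is generically zero on the others, so we may treat the components separately and assume that $\Sigma$ is irreducible. Let $r$ be the generic rank of $E$, and let $\Sigma^\circ$ be the dense Zariski open set where $\Sigma$ is smooth and $E$ is locally free. Let
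\[
Y\subset\Proj\Sym(\sO\oplus E^{\oplus r})
\]
be the closure of the bundle of frames $\epsilon:E\xrightarrow{\sim}\sO^r$ over $\Sigma^\circ$. The frame bundle is smooth and connected, so $Y$ is irreducible, geometrically reduced and proper. The classifying map is rational over each affinoid of $\Sigma$, and thus defines a point of $\Gr$ over the field $\sM(Y)$. Let $\overline W$ be the closure of its image. It is $\GL_r$-stable, and $K(\overline W)\subset\sM(Y)$.

\begin{claim}
After adding finitely many quotients, $K(\overline W)=\sM(Y)$.
\end{claim}

The space $Y$ depends only on $E$, and $\sM(Y)$ is finitely generated. So it is enough to put one given $g\in\sM(Y)$ into $K(\overline W)$. Consider the tensor construction
\[
T(E)=\big((\sO\oplus E^{\oplus r})^{\otimes a}\big)^{\oplus2}
\]
and the coherent subsheaf $\sK\subset T(E)$ of pairs whose images $s,s'$ in $\sO_Y(a)$ satisfy $s=gs'$. By relative GAGA, $g$ is a rational function over each affinoid of $\Sigma$. Hence for $a\gg0$ the sheaf $\sK$ generically contains a pair with $s'\neq0$. Add the quotient $T(E)/\sK$ to the datum. When a frame $\epsilon$ is used to identify $E$ with $\sO^r$, evaluation at the point $\epsilon\in Y$ becomes a linear map $T(K^r)\to K^2$ which does not depend on $\epsilon$. Generically on $Y$, this map takes the subspace $\epsilon(\sK)$ onto the line spanned by $(g,1)$. That subspace is defined over the new field $K(\overline W)$, and hence so is $g$. This proves the claim.

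By Lemma~\ref{lemma thimm}, the smooth locus $W\subset\overline W$ is dense and the differential of the classifying map is generically surjective onto $\Theta_W$. In a local basis of $E$, the classifying map is $(x,u)\mapsto u\cdot w(x)$ with $u\in\GL_r$, and its differential is a translate of \eqref{eq versal}. So the datum is versal, with respect to $W$, at every minimal prime of every affinoid open $\Sp A$. The primes at which it is versal with respect to $W$ form an open subset of $\Spec A$ whose formation is compatible with passing to affinoid subdomains. The complements therefore glue to the required set $Z$.
\end{proof}

\begin{proposition}\label{prop versal determined}
In Setting~\ref{setting presentation}, let $\fp\supset J$ be a prime with $\pi\notin\fp$. If the datum on $R[1/\pi]$ is versal at $\fp$, then $f$ is determined at $\fp$.
\end{proposition}

\begin{proof}
By smoothness $J_\fp=(b_1,\ldots,b_c)$, where the matrix $(\partial_kb_i)$ has rank $c$ modulo $\fp$. Let $\sO$ be a noetherian local $K$-algebra, and let $F_\sO$ be the free module formed like $F$ from $\sO^d$. Say that a submodule of $F_\sO$ has \emph{type $W$} if it is the kernel attached to a presentation of a datum $(E',M'_\lambda)$ on $\sO/J'$, where $J'$ is generated by $c$ elements, $E'$ is free of rank $r$, the $M_\lambda'$ are free, and the classifying point factors through $W$.

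This property is preserved by $\GL_d(\sO)$ and by base change, and it involves finitely many elements and equations. It holds for $N_\fp$. So for a large enough $C$, the submodule generated by $f$ over $C_{\fp\cap C}$ has type $W$. Then every $C$-deformation $f(y)$ generates a submodule of type $W$ over $P_\fp[[y]]$.

Let $\sum_{|\nu|=j}e_\nu y^\nu$ be its initial form, set $\sO=P_\fp[y]/(y)^{j+1}$, and let $N'\subset F_\sO$ be generated by $f(y)$. By \eqref{eq initial}, $N'$ and $N\sO$ agree modulo $(y)^j$. We move $N'$ to $N\sO$ by three transformations of the form
\begin{equation}\label{eq infinitesimal}
1+\sum_{|\nu|=j}y^\nu\xi_\nu,\qquad\xi_\nu\in\fg_\fp.
\end{equation}
Such transformations form a group and preserve type $W$.

First, the ideal $J'$ contains elements $b_i'\equiv b_i$ modulo $(y)^j$. They generate it, because $J'$ has $c$ generators and the $b_i$ generate $J_\fp$ minimally. By the rank condition, a transformation \eqref{eq infinitesimal} takes $b'$ to $b$, so we may assume $J'=J\sO$.

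Second, $E'$ is now a free quotient of $(\sO/J\sO)^d$ which is constant modulo $(y)^j$. Since $\gl_d$ surjects onto the tangent spaces of the Grassmannian, we may assume that it is constant.

Third, in a constant basis of $E'$ the classifying point still factors through $W$, as $W$ is $\GL_r$-stable. It agrees with $w$ modulo $(y)^j$, so it differs from $w$ by an element of $\bigoplus_{|\nu|=j} y^\nu w^*\Theta_W$. Every element of the source of \eqref{eq versal} is induced by an element of $\fg_\fp$ which preserves $J_\fp$ and the kernel of $P_\fp^d\to E_\fp$. Versality therefore removes the remaining difference.

Thus a single transformation \eqref{eq infinitesimal} takes $f(y)$ into $(N\sO)^l$. This says that $e_\nu+\theta(\xi_\nu)=0$ in $M_\fp^l$.
\end{proof}

\section{Nilpotent thickenings in characteristic zero}\label{section zero}

In this section we prove determinacy at the generic points of a proper space which need not be reduced.

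\begin{setting}\label{setting zero}
Assume that $K$ has characteristic zero. Let $R=P/J$ carry the trivial datum, and let $\Sp R[1/\pi]$ be open in a proper rigid space $X$. Let $\fp$ be a minimal prime over $J$ with $\pi\notin\fp$. Set $\Lambda=R_\fp$, with maximal ideal $\fm$ and residue field $L$.
\end{setting}

By generic smoothness, a regular system of parameters of $P_\fp$ has a Jacobian matrix of maximal rank modulo $\fp$. We call a $K$-derivation of $L$ \emph{analytic} if it is induced by an operator $\sum a_k\partial_k$ with $a_k\in L$. No continuity is imposed on other derivations.

\begin{lemma}\label{lemma derivations}
Every $K$-derivation of $L$ is the sum of an analytic derivation and one induced by a $K$-derivation of $\Lambda$.
\end{lemma}

\begin{proof}
Choose $a$ with $\fm^{a+1}=0$. Let $\Sigma\subset X$ be the reduced irreducible component corresponding to $\fp$, and let $E$ be the restriction to $\Sigma$ of the sheaf of principal parts of order $a$ of $X$. It is a coherent $\sO_\Sigma$-algebra, whose fiber at $\fp$ is
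\[
\Lambda'=L[\zeta_1,\ldots,\zeta_n]/\big((\zeta)^{a+1},\,f(z+\zeta)\big).
\]
Taylor expansion $g\mapsto g(z+\zeta)$ defines a $K$-algebra map $\tau:\Lambda\to\Lambda'$.

We construct a left inverse of $\tau$. For $\varepsilon_1,\ldots,\varepsilon_n\in\fm$, the finite Taylor sum $g\mapsto g(z+\varepsilon)$ is a ring map $P_\fp\to\Lambda$. By the Jacobian condition and Newton's method, we can choose $\varepsilon$ so that it kills $\fp$. It then induces a section $s:L\to\Lambda$. Define $\rho$ by $\rho|_L=s$ and $\rho(\zeta)=-\varepsilon$. We have $\rho(g(z+\zeta))=g(z+\varepsilon-\varepsilon)=g$. Hence $\rho:\Lambda'\to\Lambda$ is well defined and $\rho\tau=\mathrm{id}$. Both maps induce the identity of $L$.

Consider on $\Sigma$ the datum formed by $E$ and the quotient of $E^{\otimes2}\oplus E$ by the graph of the multiplication. By Proposition~\ref{prop generic versality} it is versal at $\fp$ after adding quotients. Choose a basis $\Lambda'\cong L^r$, with classifying point $w\in W(L)$. Applying a $K$-derivation $D$ of $L$ to $w$ gives an element of $w^*\Theta_W$. By versality it is the image of a pair $(v,\xi)$ with $v$ analytic and $\xi\in\gl_r(L)$. The operator $D'=D-v-\xi$ on $L^r$, extended to tensors by the Leibniz rule, then preserves the graph of the multiplication. That is, $D'$ is a derivation of $\Lambda'$ extending $D-v$. In characteristic zero derivations preserve the nilradical, so $\rho D'\tau$ is a derivation of $\Lambda$ which induces $D-v$ on $L$.
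\end{proof}

Let $P^\sh$ be a strict henselization of $P_\fp$. The $\partial_k$ extend uniquely to $P^\sh$.

\begin{lemma}\label{lemma nash coordinates}
There are an \'etale $K[t_1,\ldots,t_s]$-algebra $S$, an ideal $J_0\subset S$ and a $K$-algebra map $S\to P^\sh$ such that $J_0P^\sh=JP^\sh$ and the matrix $(\partial_kt_i)$ has rank $s$ over the residue field of $P^\sh$.
\end{lemma}

\begin{proof}
Set $\overline\Lambda=P^\sh/JP^\sh$, with residue field $\overline L$. Call a \emph{model} a flat local $K$-algebra map $\Lambda_0\to\overline\Lambda$, where $\Lambda_0$ is artinian and essentially of finite type over $K$, and its maximal ideal $\fm_0$ generates that of $\overline\Lambda$. Models exist: choose a coefficient field of $\overline\Lambda$ containing $K$, and descend the structure constants to a finitely generated subfield. Take a model whose residue field $K_0$ has minimal transcendence degree over $K$.

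\begin{claim}
Every $K$-derivation of $\Lambda_0$ has image in $\fm_0$.
\end{claim}

Otherwise $\delta t$ is a unit for some derivation $\delta$ and some $t\in\Lambda_0$. Write $\Lambda_0$ as the generic local ring of an irreducible $K$-scheme $Y$ of finite type on which $\delta$ and $t$ are defined and $\delta t$ is invertible. Choose a closed point $x\in Y$. After replacing $t$ by $\mu(t)$, where $\mu$ is the minimal polynomial of $t(x)$, and rescaling $\delta$ near $x$, we have $t(x)=0$ and $\delta t=1$. Set $Y_1=\{t=0\}$. The Nagata--Zariski--Lipman lemma \cite[Theorem~30.1]{Mat86} gives $\widehat\sO_{Y,x}\cong\widehat\sO_{Y_1,x}[[t]]$. Pointed $K$-schemes of finite type with isomorphic completed local rings have a common \'etale neighborhood \cite[Corollary~2.6]{Art69}, so there are \'etale maps $Y\leftarrow Y'\to Y_1\times\mathbb A^1$ with $Y'\neq\varnothing$. As $\overline\Lambda$ is strictly henselian, $\Spec\overline\Lambda\to Y$ lifts to $Y'$. Composing with the smooth map $Y'\to Y_1$ gives a model of smaller transcendence degree. This proves the claim.

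By flatness $\Der_K(\Lambda_0,\overline\Lambda)=\Der_K(\Lambda_0)\otimes_{\Lambda_0}\overline\Lambda$. A derivation of $\Lambda$ extends to $\overline\Lambda$, and by the claim the induced derivation of $\overline L$ kills $K_0$. Let $t_1,\ldots,t_e$ be a transcendence basis of $K_0$. The vectors $(Dt_1,\ldots,Dt_e)$ for $D\in\Der_K(L)$ span $\overline L^e$. By Lemma~\ref{lemma derivations}, those with $D$ analytic already span it.

Choose a coefficient field $K_0\subset\Lambda_0$ containing $K$, and lift $K_0\to\overline\Lambda$ to $P^\sh$ by lifting the $t_i$ and applying Hensel's lemma. Minimal generators of $\fm_0$ are also minimal generators of the maximal ideal of $\overline\Lambda$. Lift them to $P^\sh$ and complete them, by elements of $JP^\sh$, to a regular system of parameters $t_{e+1},\ldots,t_s$. The kernel of $K_0[t_{e+1},\ldots,t_s]\to\Lambda_0$ generates an ideal of $P^\sh$ which is contained in $JP^\sh$ and has the same colength, so the two ideals are equal.

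Let $S_0\subset K_0$ be an \'etale $K[t_1,\ldots,t_e]$-algebra containing the coefficients of generators of this kernel. Take $S=S_0[t_{e+1},\ldots,t_s]$, and let $J_0$ be the ideal with these generators. The differentials of $t_{e+1},\ldots,t_s$ are independent over $\overline L$, and their common kernel is spanned by the analytic derivations. On that kernel the differentials of $t_1,\ldots,t_e$ are independent, by the previous paragraph. This gives the rank condition.
\end{proof}

\begin{proposition}\label{prop zero determined}
In Setting~\ref{setting zero}, $f$ is determined at $\fp$.
\end{proposition}

\begin{proof}
The data of Lemma~\ref{lemma nash coordinates} are of finite presentation. So for a large enough $C$ there is an \'etale $C$-algebra $C'$ with maps $S\to C'\to P^\sh$ such that $J_0C'=(f)C'$. Let $f(y)=\phi(f)$ be a $C$-deformation. By \'etaleness $\phi$ extends to a map $C'\to P^\sh[[y]]$. This yields $\iota:S\to P^\sh[[y]]$ such that $\iota(J_0)$ and $f(y)$ generate the same ideal.

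By the rank condition, for each $i$ there is a derivation
\[
\delta_i=\frac{\partial}{\partial y_i}+\sum_ka_{ik}\partial_k,\qquad a_{ik}\in P^\sh[[y]],
\]
which kills $\iota(t_1),\ldots,\iota(t_s)$. As $S$ is \'etale over $K[t]$, it kills $\iota(S)$, and so it preserves the ideal generated by $f(y)$. Let $e=\sum_{|\nu|=j}e_\nu y^\nu$ be the initial form. Apply $\delta_i$ to \eqref{eq initial} and reduce modulo $J+(y)^j$ to get
\[
0=\frac{\partial e}{\partial y_i}+U\sum_ka_{ik}\partial_kf.
\]
The first term is homogeneous of degree $j-1$, so multiplication by $U^{-1}$ does not change it. Hence its coefficients vanish in $Q\otimes_PP^\sh$. As $K$ has characteristic zero and $P_\fp\to P^\sh$ is faithfully flat, all the $e_\nu$ vanish in $Q_\fp$.
\end{proof}

\section{Proof of the algebraization theorem}\label{section proof}

Suppose that $R=P/J$, that $U=\Sp R[1/\pi]$ is open in a rigid space $X$, and that $Z\subset X$ is a closed analytic subspace. Let $I(Z)\subset P$ be the preimage of $\pi\mathfrak a$, where $\mathfrak a=\ker(R\to\sO_Z(U\cap Z))$. The primes of $R$ not containing $I(Z)R$ are those of $R[1/\pi]$ outside $Z$. The generic fiber of $R/I(Z)^mR$ is open in the subspace $Z_m\subset X$ defined by $\sI_Z^m$, which is proper if $Z$ is.

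\subsection{Proof of Theorem~\ref{thm main}}
If $R=\widehat B$, the completion of a projective closure of $\Spec B$ gives (2). The generic fiber of a proper formal scheme is proper \cite{Lut90}, so (2) implies (3).

Assume (3), with proper ambient space $X$. We argue by induction on $\dim X$, starting from $X=\varnothing$. In that case $\pi$ is nilpotent in $R$, so $R$ is itself of finite type and every datum on it is algebraizable.

\smallskip\noindent\emph{The field $K$ has characteristic zero.} We use the trivial datum. Let $\sN$ be the nilradical of $\sO_X$ and set
\[
\sF=\sO_X\oplus\mathcal Ext^1(\Omega_X,\sO_X).
\]
Let $Z\subset X$ be a nowhere dense closed analytic subset outside of which all $\sN^i\sF/\sN^{i+1}\sF$ are locally free on $X_{\mathrm{red}}$. Then the associated primes of $\sF(U)$ outside $Z$ are minimal primes of $A=R[1/\pi]$. Dualizing the Jacobian presentation $A^l\to A^n\to\Omega_X(U)\to0$ gives an exact sequence
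\[
0\to\Ext^1_A(\Omega_X(U),A)\to Q[1/\pi]\to A^{l'}
\]
for some $l'$. So the associated primes of $Q$ not containing $I(Z)$ are minimal over $J$ and do not contain $\pi$. By Proposition~\ref{prop zero determined}, $f$ is determined at these primes. The rings $R/I(Z)^mR$ are algebraizable by induction, and Proposition~\ref{prop determinacy} shows that $R$ is algebraizable.

\smallskip\noindent\emph{The field $K$ has characteristic $p$.} Here the induction proves a stronger statement.

\begin{claim}
A tensor datum $(E,M_\lambda)$ on $R$ whose generic fiber extends to a datum on $X$ is algebraizable.
\end{claim}

\begin{proof}
We first reduce to the case where $X$ is geometrically reduced. For a power $q$ of $p$, let $X'$ be the schematic image of the relative Frobenius $X\to X^{(q)}$. It is proper, of the same dimension as $X$, and $X\to X'$ is finite. Over a complete algebraically closed extension of $K$, its structure sheaf is the sheaf of $q$th powers. So $X'$ is geometrically reduced for $q\gg0$. Let $R'\subset R$ be the image of $V\langle z_1^q,\ldots,z_n^q\rangle$. Then $R$ is finite over $R'$, and $\Sp R'[1/\pi]$ is an open subspace of $X'$ with preimage $U$.

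Regard the square-zero extension $E'=R\oplus E$ as a finite $R'$-algebra. We form a datum on $R'$ with underlying module $E'$ and the following quotients:
\begin{enumerate}
\item the projections $E'\to R$ and $E'\to E$;
\item the quotients of $R'\oplus E'$ and $E'^{\otimes2}\oplus E'$ by the graphs of the unit and the multiplication;
\item each $M_\lambda$, viewed as a quotient of a tensor construction on $E'$ through the surjections $E'\to R$ and $E'^{\otimes_{R'}a}\to E^{\otimes_Ra}$ for $a\geq1$.
\end{enumerate}
Its generic fiber extends to $X'$ by the same construction. Suppose that it is algebraized over $B'$. The map $(1+\pi B')^{-1}B'\to R'$ is faithfully flat, so the direct sum decomposition, the graph conditions and the algebra axioms descend. After inverting an element of $1+\pi B'$, the quotients (1) and (2) therefore define a finite $B'$-algebra $B$ and a finite $B$-module $E_B$. For the same reason the quotients (3) define $B$-module quotients of the $T_\lambda(E_B)$. As $\widehat B=B\otimes_{B'}R'=R$, this algebraizes the original datum.

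So assume that $X$ is geometrically reduced. By Proposition~\ref{prop generic versality} we may add quotients on $X$ so that the datum is versal outside a nowhere dense closed analytic subset $Z$. We extend each new quotient to $R$ by taking the image of $T(E)$ in its module of sections over $U$. The enlarged datum is algebraizable over every $R/I(Z)^mR$ by induction. By Proposition~\ref{prop versal determined} it satisfies the second hypothesis of Proposition~\ref{prop determinacy}. It is therefore algebraizable, and so is the original datum.
\end{proof}

Applying the claim to the trivial datum finishes the proof of Theorem~\ref{thm main}.\qed

\subsection{Proof of Theorem~\ref{thm singular locus}}
Let $Z\subset X$ be a proper closed subspace with smooth complement. The trivial datum is versal outside $Z$, with $W$ a point, and the rings $R/I(Z)^mR$ are algebraizable by Theorem~\ref{thm main}. We conclude by Propositions~\ref{prop versal determined} and~\ref{prop determinacy}.\qed

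\subsection{Proof of Corollary~\ref{cor nagata}}
By Theorem~\ref{thm main} it suffices to show that $R$ is not algebraizable, and for this we follow Whitney's cross-ratio argument. The series $\gamma$ is entire and not a polynomial. Its Gauss norms grow faster than any power of the radius, so it is transcendental over $K(t)$.

Suppose that $R=\widehat B$ with $B$ of finite type, so that $B\to R$ is regular. Let $\fp=(x,y)\subset R$ and let $\fq$ be its preimage in $B$. The ring $R_\fp$ is reduced, one-dimensional and not regular. Hence $B_\fq$ is reduced and not regular, so it is one-dimensional and $\fq R_\fp=\fp R_\fp$. The tangent cone of $R_\fp$ is thus a base change of that of $B_\fq$. It consists of five lines in a plane, and their cross-ratios are therefore algebraic over the residue field $\kappa(\fq)$. In particular $t$ and $\gamma$ are algebraic over $\kappa(\fq)$.

On the other hand, $\dim R=3$ and the minimal primes of $\fq R$ have height one, so $\dim R/\fq R\leq2$. The ring $R/\fq R$ is $V$-flat, so its special fiber is nonempty of dimension at most one. This is also the special fiber of the $V$-flat domain $B/\fq$. Hence $\kappa(\fq)$ has transcendence degree at most one over $K$, contradicting the algebraic independence of $t$ and $\gamma$.\qed

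\end{document}
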